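\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Herman quasicircles and Julia sets of positive area]{Julia sets of positive area for bicritical quasicircle maps with bounded type rotation number}
\author{Claude}
\date{Autonomous unpublished manuscript}

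\begin{document}

\begin{abstract}
We prove complex a priori bounds for a class of maps with two critical points, with constants that do not deteriorate when the partial quotients of the rotation number grow. As an application, we construct a cubic rational map whose free critical points lie on a Herman quasicircle of bounded type and whose Julia set has positive area. This answers a question of Lim.
\end{abstract}

\maketitle

\section{Introduction}

Complex {\it a priori} bounds place all renormalizations of a map in one compact family of holomorphic maps. For multicritical circle maps of bounded type they were obtained by Estevez, Smania and Yampolsky \cite{ESY}, following \cite{Yam}. Lim \cite{L1,L2} has developed a parallel theory for {\it Herman quasicircles}. These are invariant quasicircles on which a rational map is conjugate to an irrational rotation, and which do not lie in the closure of a rotation domain.

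Lim's class $\mathcal X_{d_0,d_\infty,\theta}$ consists of the rational maps of degree $d_0+d_\infty-1$ with two properties. The only non-repelling cycles are the fixed points $0$ and $\infty$, of local degrees $d_0,d_\infty\geq2$. A Herman quasicircle of rotation number $\theta$ separates them and contains all other critical points. He asks in \cite[\S1.2]{L2} whether, for $\theta$ of bounded type, the Julia set of such a map has zero area, and whether its dimension is less than $2$. With a Siegel disk or a Herman ring in place of the quasicircle, the area is indeed zero \cite{P1,M2,L2}. We answer both questions in the negative, inside the antipode-preserving family studied in \cite{BBM}:
\[
f_{\alpha,\rho}(z)=e^{2\pi i\alpha}\,\frac{z^2(1+z)}{z-\rho},\qquad \alpha\in\R,\quad\rho>0 .
\]

\begin{theorem}\label{main}
There are $\alpha,\rho$ and a number $\theta$ with periodic continued fraction such that $f_{\alpha,\rho}\in\mathcal X_{2,2,\theta}$ and the Julia set of $f_{\alpha,\rho}$ has positive area.
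\end{theorem}

Quadratic Julia sets of positive area were found by Buff and Ch\'eritat \cite{BC}, and with bounded combinatorics by Avila and Lyubich \cite{AL}. The closest earlier result is Yang's cubic map with a smooth Herman curve and a Julia set of positive area \cite{Y}, whose construction does not give bounded type. Our $\theta$ has large partial quotients, and we make no claim about the golden mean or about Blaschke products.

Our argument resembles those of \cite{ESY,Yam} in following an orbit from level to level until it jumps away from the invariant curve, and then applying the Schwarz lemma. There this is done for backward orbits, and here for escaping ones. Since our curve is not round, the theorem of Inou and Shishikura \cite{IS} replaces the real bounds. The principle that area is positive when going deeper is much likelier than escaping is due to Avila and Lyubich. The recapture of escaping orbits by a rotation domain goes back to \cite{M2,BC}. What we add is a renormalization step in which the two critical points interact: it folds a thin ring back and forth across a thick one, and the thick ring becomes a trap. This step can be repeated periodically.

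\section{Preliminaries}

We write $\DD_r(z)$ for a Euclidean disk and $[a_0,a_1,\dots]$ for a continued fraction in $(0,1)$. Constants in $O(\cdot)$ and $\asymp$ are universal until Section~\ref{sec:area}. Put
\[
P(z)=z(1+z)^2,\qquad v=P(-1/3)=-4/27,\qquad \Exp Z=ve^{2\pi iZ}.
\]
We call $\Im Z$ the {\it height} of $Z$ and of $\Exp Z$. A hat denotes the lift of a set or of a map by $\Exp$.

\subsection{Herman rings and quasicircles}

\begin{theorem}\label{known}
\begin{enumerate}
\item[(a)] {\rm\cite{S1}} A cubic rational map has at most one cycle of Herman rings.
\item[(b)] {\rm(\cite{S1,Z}, see \cite[\S2.1]{L1})} Each boundary component of an invariant Herman ring of bounded type is a quasicircle containing a critical point.
\item[(c)] {\rm\cite[Theorem A]{L1}} Suppose that such a ring of a cubic map separates the fixed points $0,\infty$, both of local degree $2$, and has the other critical points on its boundary. Then the dilatation of these quasicircles depends only on the bound for the partial quotients.
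\item[(d)] {\rm\cite{P2}} A holomorphic map which restricts to a homeomorphism of a quasicircle, with a critical point on it and with rotation number of bounded type, is conjugate there to a rotation.
\end{enumerate}
\end{theorem}

\subsection{The Inou--Shishikura class}
Let $V$ be the image under $u\mapsto-4u/(1+u)^2$ of the exterior, in the sphere, of the ellipse
\[
\Big(\frac{\Re u+0.18}{1.24}\Big)^2+\Big(\frac{\Im u}{1.04}\Big)^2\le1 .
\]
Let $V'$ be obtained from $\{|P|<|v|e^{4\pi}\}$ by removing $(-\infty,-1]$ and the component of $\{|P|\le|v|e^{-4\pi}\}$ containing $-1$. Then $\DD_{1/2}(0)\subset V\Subset V'$. A univalent map is {\it normalized} if it fixes $0$ with derivative $1$.

\begin{theorem}[{\cite[Main Theorem 1 and \S\S4--5]{IS}}]\label{IS}
Let $g(z)=z+z^2$, or let $g=P\circ\varphi^{-1}$ with $\varphi:V\to\C$ normalized univalent and quasiconformally extendable. In the second case $|g''(0)-4.91|\le1.14$. In both cases the critical orbit converges to $0$. Normalize the Fatou coordinates so that the attracting one vanishes at the critical point and the horn map $h$ satisfies $h(Z)-Z\to0$ as $\Im Z\to+\infty$. Then $\Exp\circ h\circ\Exp^{-1}$ has a restriction $P\circ\chi^{-1}$ with $\chi$ normalized univalent on $V'$.
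\end{theorem}

We need two numerical remarks. First, consider the sector
\[
\cS=\{7.5\cdot10^{-4}\le|1+z|\le8.3\cdot10^{-4},\ |\arg(1+z)|\le3\pi/4\}.
\]
It lies in $V'$, since $|v|e^{-4\pi}<5.2\cdot10^{-7}$. It misses $\overline V$: the ellipse contains the disk $|1-u|\le0.029|1+u|$, so $|1+z|\ge0.029^2$ on $\overline V$. Since $P(z)\approx-(1+z)^2$ on $\cS$,
\begin{equation}\label{sector}
\text{on $\Exp\DD_{0.01}(Z)$, $\Im Z=1.97$, there is a branch of $P^{-1}$ with values in $\cS$.}
\end{equation}

Fix analytic Jordan domains with $\overline V\cup\cS\subset V_1\Subset V_2\Subset V'$. Let $\cF$ be the compact class of maps $g=P\circ\varphi^{-1}$ with $\varphi$ normalized univalent on $V_2$. We write $U=\varphi(V)$ and $U^i=\varphi(V_i)$. For $g(z)=z+z^2$ we put $U=\C\setminus(-\infty,-1]$, which contains the parabolic basin.

Second, for $g(z)=z+az^2+\cdots$ in $\cF$ we have $1.8<|a|<3.1$, and $|g|\le9/8$ on $\DD_{1/8}(0)\subset U$. In the coordinate $u=-1/(az)$, Cauchy's estimates give
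\begin{equation}\label{transl}
|u(g(z))-u(z)-1|\le200/|u(z)|\qquad\text{for }|u(z)|\ge10^4 .
\end{equation}
This also holds for $z+z^2$.

\subsection{Three standard lemmas}

\begin{lemma}[{\cite[\S2.5]{S2}}]\label{fatou}
Let $F$ be holomorphic on a vertical strip of width at least $10$, with $|F(\zeta)-\zeta-1|<1/4$ and $|F'-1|<1/4$. There is a univalent $\Phi$ with $\Phi\circ F=\Phi+1$, which identifies the space of orbits with $\C/\ZZ$. It is unique up to an additive constant and, once normalized, depends continuously on $F$.
\end{lemma}

\begin{lemma}[{Schwarz lemma, see \cite[Chapters 2--3]{M1}}]\label{schwarz}
Let $X$ be a closed forward invariant set of a rational map $F$, with at least three points and containing the critical values. In the hyperbolic metric of $\overline\C\setminus X$ we have $\|F'(z)\|\ge1$ whenever $F(z)\notin X$. If a path of length at most $d$ joins $z$ to $F^{-1}(X)$, then $\|F'(z)\|\ge\Lambda(d)>1$.
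\end{lemma}

Given a bounded set $X\subset\C$ and $C>1$, call a dyadic square of side $\ell$ {\it porous} if it meets $X$ and lies within distance $C\ell$ of a disk of radius $\ell/C$ disjoint from $X$.

\begin{lemma}\label{packing}
The total area of the porous squares of side at most $r$ is bounded by a constant, depending on $C$, times the area of the $r$-neighborhood of $X$.
\end{lemma}

\begin{proof}
On the concentric disk of radius $\ell/2C$ the distance to $X$ is comparable to $\ell$. So these smaller disks have bounded overlap. They lie in a neighborhood of $X$ of radius comparable to $r$.
\end{proof}

\section{Complex {\it a priori} bounds}

\subsection{Symmetric pairs}
Let $T>1$ and $y\ge-1$, and let $g(z)=z+az^2+\cdots$ be either $z+z^2$ or a map in $\cF$. Put
\[
\alpha=\frac{\tanh\pi y}{T},\qquad \rho=\Big(\frac{\pi}{|a|T\cosh\pi y}\Big)^2,\qquad
\mu=\frac1{2\pi}\log\frac{v^2}\rho=|y|+\frac{\log T}\pi+O(1).
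\]

\begin{definition}
The \emph{symmetric pair} $(G,\sigma)$ with data $(g,T,y)$ is given by
\begin{align*}
&\sigma(z)=-\rho/\bar z,&&G=f_{\alpha,\rho},&&\text{if }g(z)=z+z^2\ (\text{a \emph{cubic} pair}),\\
&\sigma(z)=-\rho e^{\pi i\alpha}/\overline{g(z)},&&G=\sigma\circ\sigma,&&\text{if }g\in\cF .
\end{align*}
\end{definition}

In both cases $\sigma$ is antiholomorphic and commutes with $G$, and
\begin{equation}\label{G}
G(z)=e^{2\pi i\alpha}\,g(z)\,\overline{\sigma(z)/g(\sigma(z))}.
\end{equation}
Thus for large $T$ the map $G$ is close to $g$ away from $0$. We denote by $c$ its critical point near that of $g$.

The function $l(z)=\frac1{2\pi i}\log(g(z)/z)$, $l(0)=0$, is holomorphic on $U$, and on $U^2$ if $g\in\cF$. With $z=\Exp Z$, we use the commuting lifts
\[
\hat G(Z)=Z+\alpha+l(z)+\overline{l(\sigma z)},\qquad
\hat\sigma(Z)=\begin{cases}\bar Z-\frac12+i\mu&\text{(cubic pair)},\\[2pt] \overline{Z+l(z)}+\frac{\alpha-1}2+i\mu&(g\in\cF).\end{cases}
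\]
We have $\hat\sigma^2=\mathrm{id}-1$ in the first case and $\hat\sigma^2=\hat G-1$ in the second.

\subsection{Complex bounds for symmetric pairs}

\begin{theorem}[{\bf Complex bounds}]\label{bounds}
There is a universal $T_*$ with the following property. For every symmetric pair with $T\ge T_*$ there are $\tilde g\in\cF$, $\tau\in\C$ and an injection $\iota:\C^*\to\C^*$ such that the \emph{renormalization} $\tilde\sigma=v^2e^{2\pi i\tau}/\overline{\tilde g}$ satisfies
\[
\iota(\tilde\sigma(w))=\sigma(G^k(\iota(w))),\qquad k=k(w)\ge1,\quad w\in\tilde U^2\setminus\{0\}.
\]
The orbit $\iota(w),\dots,G^k(\iota(w))$ and its $\sigma$-image lie in $U\setminus\{0\}$. Moreover, $\tilde g$ and $\tau$ depend continuously on the data, and
\begin{equation}\label{tau}
|\Re\tau+T/2|\le T/20,\qquad|\Im\tau-Ty|\le T(1+|y|)/20 .
\end{equation}
\end{theorem}

We call this orbit the {\it passage} of $w$. The point of the theorem is that $\cF$ depends neither on $T$ nor on $y$.

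\subsection{Proof of Theorem \ref{bounds}}
Throughout, $T$ is large and $R=10^5$. We first find a coordinate in which $G$ is almost a translation, as in \cite{S2}.

\begin{lemma}\label{time}
The map $G$ has fixed points
\[
z_{1,2}=\pm\frac{\pi i}{aT}(1\mp\tanh\pi y)(1+O(1/T)).
\]
Define $z(\zeta)$ by $(z-z_1)/(z-z_2)=e^{2\pi i\zeta/T}$, so that $z(0)=\infty$ and $z(\zeta_*)=0$ for some $\zeta_*=T/2+iTy+O(1)$. On
\[
\cD=\{\dist(\zeta,T\ZZ)>R/2,\ \dist(\zeta,\zeta_*+T\ZZ)>T/20\}
\]
the map $G$ has a lift $G^\sharp$ with $|G^\sharp(\zeta)-\zeta-1|<1/200$. On $\{|\Re\zeta-T/4|\le T/8\}$ the map $\sigma$ has a lift $\sigma^\sharp(\zeta)=\bar\zeta-\bar\zeta_*+O(1)$.
\end{lemma}

\begin{proof}
Put $E=|z|+\rho/|z|+1/T$. On the annulus where $E$ is smaller than a small universal constant, \eqref{G} gives
\[
G(z)/z-1=2\pi i\alpha+az+\bar a\rho/z+O(E^2).
\]
The main term vanishes at $\pm\frac{\pi i}{aT}(1\mp\tanh\pi y)$. At a definite relative distance from these two points its modulus is $\asymp E$. Rouch\'e's theorem gives exactly two fixed points $z_1,z_2$ in the annulus, as stated. By the maximum principle,
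\[
G(z)-z=b(z)(z-z_1)(z-z_2),\qquad b(z)=a(1+O(E)).
\]
Consequently
\[
G^\sharp(\zeta)-\zeta=\frac T{2\pi i}\log\frac{1+b(z)(z-z_2)}{1+b(z)(z-z_1)}=1+O(E).
\]
The identities
\[
z=z_2+\frac{z_1-z_2}{1-e^{2\pi i\zeta/T}},\qquad\frac1z=\frac1{z_2}+\frac{1/z_1-1/z_2}{1-e^{2\pi i(\zeta-\zeta_*)/T}}
\]
and $|z_1z_2|\asymp\rho$ show that on $\cD$
\begin{equation}\label{small}
|z|=O(1/T+1/\dist(\zeta,T\ZZ)),\qquad\rho/|z|=O(1/T).
\end{equation}
This proves the bound on $G^\sharp$ far from $T\ZZ$. At bounded distance from $0$ we have $z(\zeta)\sim-1/(a\zeta)$ as $T\to\infty$, and the bound follows from \eqref{transl}.

Since $\sigma$ commutes with $G$ and $\sigma(z)=-(\rho/\bar z)(1+O(E))$, it exchanges $z_1$ and $z_2$. On the last strip $E=O(1/T)$, so
\[
\sigma(z)-\sigma(z_i)=\rho\,\overline{(z-z_i)/(zz_i)}\,(1+O(1/T)),\qquad i=1,2.
\]
Dividing one of these relations by the other gives the formula for $\sigma^\sharp$.
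\end{proof}

We identify subsets of $\{|\Re\zeta|<T/2\}$ with their images under $z(\cdot)$. Put
\begin{gather*}
\Sigma_\pm=\{R<\pm\Re\zeta<3T/8\},\qquad M_\pm=\{|\Re\zeta\mp T/4|\le T/9\},\\
\Pi=\{|\Re\zeta|\le R,\ \Im\zeta\ge R\}.
\end{gather*}
Lemma~\ref{fatou} gives coordinates $\Phi_\pm$ on $\Sigma_\pm$. They extend univalently along orbits to the $R/10$-neighborhood of $\Sigma_\pm\cup\Pi$. The functional equation and Koebe's theorem then give
\begin{equation}\label{Phi}
|\Phi_\pm'-1|\le1/100\quad\text{on }\Sigma_\pm\cup\Pi .
\end{equation}
By Theorem~\ref{IS} and compactness, the orbit of $c$ enters $\Sigma_+$ in bounded time. We normalize by $\Phi_+(G^kc)=k$.

For orbits going from $\Sigma_-$ to $\Sigma_+$, put $h=\Phi_+\circ G^k\circ\Phi_-^{-1}-k$ and $\tilde g=\Exp\circ h\circ\Exp^{-1}$. High orbits simply cross $\Pi$, so $\tilde g$ is univalent near $0$ and extends to fix $0$. We normalize $\Phi_-$ so that $h(Z)-Z\to0$ as $\Im Z\to+\infty$.

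Let $\Sigma_0$ be the half-open strip between the line $\Re\zeta=-T/4$ and its image under $G^\sharp$. We define $\iota$ as the inverse of the bijection $\Exp\circ\Phi_-:\Sigma_0\to\C^*$.

\begin{lemma}\label{horn}
For large $T$ the map $\tilde g$ restricts to an element of $\cF$. For $w\in\tilde U^2\setminus\{0\}$, the orbit of $\iota(w)$ runs through $\Sigma_-$, reaches $\Sigma_+$ and runs through it. It stays in $U$, and between the two runs it avoids $M_\pm$. The orbit of $c$ does the same, without the first run. Furthermore,
\begin{equation}\label{norm}
\Phi_\pm(iR)=O(1),\qquad\Im\Phi_-(iR)\ge-3,\qquad\Phi_+-\Phi_-=O(1)\text{ on }\Pi .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider a sequence of pairs with $T\to\infty$ and $g\to g_\infty$. By \eqref{Phi}, the coordinates $\Phi_\pm$ converge up to constants to Fatou coordinates of $g_\infty$. The constants converge as well: one is read off the critical orbit, and the other off the derivative at $0$ of a convergent sequence of univalent maps. The limits are normalized as in Theorem~\ref{IS}. Let $\chi$ be the map which that theorem gives for $g_\infty$, and fix $V_2\Subset V_3\Subset V'$.

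For $w$ near $0$ the orbit crosses $\Pi$. For the remaining $w\in\chi(\overline{V_3})$, the orbits of $g_\infty$ go from the repelling to the attracting petal in bounded time, within a compact subset of $U\setminus\{0\}$. The same then holds for $G$, and this compact set misses $M_\pm$ by \eqref{small}. Hence $\tilde g\circ\chi\to P$ on $V_3$.

The only critical point of $G$ which these orbits can meet is $c$, so the only critical value of $\tilde g$ is $v$. The branch of $P^{-1}\circ\tilde g\circ\chi$ close to the identity is therefore well defined, even near $-1/3$. It tends to the identity. Thus eventually $\tilde g=P\circ\tilde\varphi^{-1}$ with $\tilde\varphi$ normalized univalent on $V_2$.

Next, the half-strip between $[iR,i\infty)$ and its $G^\sharp$-image shows that $\tilde g$ continues univalently to the disk of all points of height greater than $\Im\Phi_-(iR)+2$. By Koebe's theorem, the arc $\tilde\varphi([-1/3,0])$ lies in $\{|z|\le3\}$, hence above height $-1$. It ends at a critical point of $\tilde g$, so $\Im\Phi_-(iR)+2\ge-1$. Finally, $\Phi_+=h\circ\Phi_-$ on $\Pi$, and $h-\mathrm{id}$ is bounded above height $1$.
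\end{proof}

\begin{proof}[Proof of Theorem \ref{bounds}]
The map $\sigma^\sharp:M_+\to\Sigma_-$ commutes with $G^\sharp$. It induces an anticonformal isomorphism between the two cylinders of orbits, so
\begin{equation}\label{glue}
\Phi_-\circ\sigma^\sharp=\overline{\Phi_+}+\tau
\end{equation}
for some $\tau$. The run through $\Sigma_+$ of the orbit of $\iota(w)$ contains a point $p$ with $\sigma(p)\in\Sigma_0$. Since $\Exp\Phi_+(p)=\tilde g(w)$, we get $\sigma(p)=\iota(\tilde\sigma(w))$. Along the passage $|\sigma|=O(1/T)$, so its $\sigma$-image lies in $U$. Continuity follows from Lemma~\ref{fatou}.

Put $\zeta_\pm=\pm T/4+iTy/2$ and $e_\pm=\Phi_\pm(\zeta_\pm)-\zeta_\pm$. Paths of length at most $T$ join both points $\zeta_\pm$ to $i\max(R,Ty/2)\in\Pi$. By \eqref{Phi} and \eqref{norm},
\[
|e_+-e_-|\le T/50+O(1),\qquad|e_+|\le T(1+|y|)/200+O(1).
\]
As $\sigma^\sharp(\zeta_+)=\zeta_-+O(1)$, relation \eqref{glue} gives
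\[
\tau=-T/2+iTy+(e_--e_+)+2i\Im e_++O(1),
\]
and \eqref{tau} follows.
\end{proof}

The orbit of $c$ likewise reaches a point $p$ with $\sigma(p)=\iota(\tilde\sigma(\tilde c))$, where $\tilde c$ is the critical point of $\tilde g$. We call the orbit from $c$ to $p$ the {\it critical passage}.

\subsection{Towers}
We will choose, in this order, a large universal constant $L$, a large odd integer $N$, a large integer $n$, and a large odd integer $A$. Let $K\ge2$ be arbitrary. The levels $j=0,n,\dots,Kn$ are called {\it special}, and for them we set $m_j=A$. All other levels $j\geq 0$ are {\it ordinary}, with $m_j=N$.

\begin{lemma}\label{tower}
There are symmetric pairs $(G_j,\sigma_j)$, $j\ge0$, the first one cubic, such that $\sigma_{j+1}=\tilde\sigma_j$ and
\[
m_j/2\le T_j\le2m_j,\qquad2\Re\tau_j=\alpha_{j+1}-m_j .
\]
Moreover, $y_j\le\log A$ for $j<Kn$, and $y_{Kn}=1$. For fixed $N$ and $n$, at ordinary levels $y_j\to\infty$ as $A\to\infty$, uniformly in $j$ and $K$.
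\end{lemma}

\begin{proof}
Set $g_{j+1}=\tilde g_j$. Since $m_j$ is odd, it is enough to solve
\[
2\Re\tau_j+m_j-\alpha_{j+1}=0,\qquad\Im\tau_j-\mu_{j+1}=0 .
\]
The unknowns are $T_j\in[m_j/2,2m_j]$ for all $j$, and $y_j\in[-1,\log A]$ for $j<Kn$. For $j\ge Kn$ we use the second equation to define $y_{j+1}>0$. By \eqref{tau} this is possible, and $y_{j+1}\ge T_jy_j/2$.

Again by \eqref{tau}, the first expression has opposite signs at the two ends of the range of $T_j$. For $j<Kn$ we have $0<\mu_{j+1}<2\log A$, so the second has opposite signs at the two ends of the range of $y_j$. Each expression depends continuously on finitely many unknowns. The Poincar\'e--Miranda theorem solves any finite initial part of the system, and compactness solves all of it.

Finally, $\mu_j\ge\pi^{-1}\log A-O(1)$ at special levels, while $\mu_{j+1}\le3N(2+y_j)$ at ordinary ones. This gives the last claim for $j<Kn$. For $j>Kn$ we have $y_j\ge A/4$.
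\end{proof}

We write $f=f_K=G_0$, and put
\[
\cP_0=\{f^k(c_0),\ \sigma_0f^k(c_0):k\ge1\},\qquad\cP_j=\{\sigma_j^k(c_j):k\ge1\}\quad(j\ge1).
\]
For every $Z$, the branch of $\iota_j\circ\Exp$ at $Z$ continues univalently to $\DD_L(Z)$, with values in $M_-$. Its lift by $\Exp$ has derivative $O(1/N)$, so these branches can be composed. For $j\ge1$ we obtain univalent {\it charts}
\[
\psi_{j,Z}:\DD_L(Z)\to\C^*,\qquad\psi_{j,Z}(Z)=\iota_0\circ\dots\circ\iota_{j-1}(\Exp Z),\qquad|\psi'_{j,Z}|=O(2^{-j}).
\]

\begin{lemma}\label{charts}
Let $j\ge1$.
\begin{enumerate}
\item[(a)] If $Z\in\hat U_j^2$, then $\psi_{j,\hat\sigma_j(Z)}\circ\hat\sigma_j=\sigma_0f^k\circ\psi_{j,Z}$ near $Z$, for some $k\ge1$.
\item[(b)] The images of a point under two charts of level $j$ lie in one grand orbit of $f$.
\item[(c)] The orbit $\cP_j$ is well defined and lies in $U_j$. Every chart $\psi$ of level $j$ satisfies $\psi^{-1}(\cP_0)=\hat\cP_j$ on its domain.
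\end{enumerate}
\end{lemma}

\begin{proof}
Items (a) and (b) follow by induction. Indeed, for $j\geq2$ one step of $\sigma_j$ is an odd number of steps of $\sigma_{j-1}$, and two branches of $\iota_{j-1}$ differ by an iterate of $G_{j-1}$.

The orbit of $c_j$ consists of the critical passage, the passages of the successive points of $\cP_{j+1}$, and their $\sigma_j$-images. So if the first $k$ points of $\cP_{j+1}$ lie in $U_{j+1}$, then the first $k+1$ points of $\cP_j$ lie in $U_j$. Induction on $k$, for all $j$ at once, gives $\cP_j\subset U_j$.

Now consider the $2L$-neighborhood of $\Sigma_0$ in the coordinate $\zeta$. By Lemma~\ref{horn}, a passage meets it only in its first run. If $\sigma_j(p)$ lies in it, then $p=O(1/T_j)$ by \eqref{small}. Since $\sigma_j$ is injective near $0$, this forces $p\in M_+$, so $p$ belongs to a second run. Hence the points of $\cP_j$ in this neighborhood are exactly those with $\Exp\Phi_-\in\cP_{j+1}$. This holds for all $j\geq0$ and proves (c).
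\end{proof}

Let $\cW_0$ be the union of the basins of $0$ and $\infty$. It is completely invariant under $f$ and $\sigma_0$. By Lemma~\ref{charts}, there are $1$-periodic sets $\cW_j\subset\C$, completely invariant under $\hat\sigma_j$, with $\psi^{-1}(\cW_0)=\cW_j$ in every chart of level $j$. If the $\sigma_j$-orbit of $\Exp Z$ stays in $U_j^2$, then $Z\notin\cW_j$, because the image of $\iota_0$ is relatively compact in $\C^*$.

\begin{lemma}\label{ring}
There is a universal $\kappa>0$ such that, for $j>Kn$, every $\sigma_j$-orbit starting in
\[
\cN_j=\{|z|\le\kappa/N,\ \rho_j/|z|\le\kappa/N\}
\]
stays in $U_j$. The map $f_K$ has an invariant Herman ring which separates $0$ from $\infty$, with rotation number
\[
\theta_K=[m_0-1,1,m_1-1,1,m_2-1,1,\dots].
\]
\end{lemma}

\begin{proof}
{\it Trapped orbits.} For small $\kappa$, points of $\cN_j$ satisfy $T\le\Im\zeta\le\Im\zeta_*-T$. The $G^\sharp$-orbit of such a point reaches $\Sigma_0$ modulo $T$, with vertical drift at most $T/100$. It arrives at a point $\iota_j(w)=z(\zeta)$, where $\zeta=\sigma^\sharp(\zeta')$ and $\Im\zeta,\Im\zeta'\ge0.98T$. By \eqref{Phi}--\eqref{glue}, both
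\[
|w|=|\Exp\Phi_-(\zeta)|\quad\text{and}\quad\rho_{j+1}/|w|=|\Exp\Phi_+(\zeta')|
\]
are at most $e^{-\pi T}$. So $w\in\cN_{j+1}$, and the induction used for $\cP_j$ proves the first claim.

{\it Invariant curves at deep levels.} Let $\Omega\supset\cN_j$ be a component of the interior of the set of points whose orbits stay in $U_j\setminus\{0\}$. It is bounded away from $0$ and $\infty$. By the maximum principle it contains the inside of each of its Jordan curves not surrounding $0$, so it is an annulus. The map $\sigma_j$ sends the circle $|z|^2=\rho_j$ to an essential loop in $\cN_j$. Thus it is an essential self-map of $\Omega$, and therefore an anticonformal automorphism. The core curve of $\Omega$ gives an analytic $\Gamma:\R\to\hat U_j$ with
\begin{equation}\label{curve}
\Gamma(x+1)=\Gamma(x)+1,\qquad\hat\sigma_j\Gamma(x)=\Gamma\Big(x+\frac{\omega-1}2\Big).
\end{equation}
Here $\omega=O(1)$, since $\hat G_j-\mathrm{id}$ is bounded.

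{\it Lifting.} Let $\Gamma$ satisfy \eqref{curve} at some level $j\ge1$. We work at level $j-1$ and omit this index. Let $Z(\zeta)$ be a branch of $\Exp^{-1}z(\zeta)$ on $\Sigma_-\cup\Pi\cup\Sigma_+$. The corresponding arguments of $z(\zeta_\pm)/z_1$ are close to $\pm\pi/2$, so $\hat\sigma\circ Z=Z\circ\sigma^\sharp$ on $M_+$. If a passage leads from $\zeta$ to $\zeta'$ in $k$ steps, then $\hat G^k(Z(\zeta))=Z(\zeta')$. Indeed, the difference is an integer, is locally constant in $w\in U_j\setminus\{0\}$, and vanishes for $w$ near $0$.

For large $x$ put
\[
\gamma(x)=\hat G^k\circ Z\circ\Phi_-^{-1}(\Gamma(x)-k),
\]
with any $k$ for which $\Gamma(x)-k\in\Phi_-(M_-)$. By the two identities above, \eqref{glue}, and $2\Re\tau=\alpha_j-m$,
\[
\hat G\gamma(x)=\gamma(x+1),\qquad\hat\sigma\gamma(x)=\gamma\Big(x+\frac{\omega-m}2\Big).
\]
Applying $\hat\sigma$ twice, we get $\gamma(x+t)=\gamma(x)+1$, with $t=m+1-\omega$ if $j>1$ and $t=m-\omega$ if $j=1$. For $j>1$, the curve $\gamma(tx)$ thus satisfies \eqref{curve} at level $j-1$, with $1/t$ in place of $\omega$.

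Starting from any $j>Kn$, we end with an analytic closed curve which winds once around $0$. On its parameter $f$ acts as the rotation by
\[
1/\big(m_0-1/(m_1+1-\dots-1/(m_{j-1}+1-\omega))\big).
\]
This number is irrational, since no iterate of $f$ is the identity. The parametrization extends to a strip, so the curve lies in a rotation domain. That domain separates $0$ from $\infty$, so it is a Herman ring with this rotation number. By Theorem~\ref{known}(a) the ring does not depend on $j$. Letting $j\to\infty$ gives $\theta_K$.
\end{proof}

\section{Applications to the area of Julia sets}\label{sec:area}

Theorem~\ref{main} follows from the next statement.

\begin{lemma}[{\bf Main Lemma}]\label{mainlemma}
One can choose $N,n,A$ so that the spherical area of the complement of the basins of $0$ and $\infty$ for $f_K$ is bounded below by a positive constant independent of $K$.
\end{lemma}

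\begin{proof}[Proof of Theorem \ref{main}]
The data $(T_0,y_0)$ lie in a compact set, so along a subsequence $f_K\to f_\infty=f_{\alpha,\rho}$. The numbers $\theta_K$ have partial quotients at most $A$, and converge to a number $\theta$ with periodic continued fraction.

By Theorem~\ref{known}, the two boundary components of the ring of $f_K$ are uniform quasicircles. Each contains one free critical point, and $\sigma_0$ exchanges them. Along a further subsequence their quasiconformal parametrizations converge. We get two $f_\infty$-invariant quasicircles $H^\pm$, which separate $0$ from $\infty$ and contain the limits of these critical points. On $H^\pm$ the map $f_\infty$ is monotone of degree one and finite-to-one. So it is a homeomorphism with rotation number $\theta$, and by Theorem~\ref{known}(d) it is conjugate to the rotation.

Let $p$ be the last point of the critical passage at level $Kn$. Since $y_{Kn}=1$, estimate \eqref{small} shows that $p$ and $\sigma_{Kn}(p)$ both have modulus $\asymp1/A$. So they have lifts in a common chart. By Lemma~\ref{charts}, their images lie on different boundary components of the ring, and they are $O(2^{-Kn})$ apart. Hence $H^+$ meets $H^-$, and by minimality $H^+=H^-=H$.

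The curve $H$ is minimal and contains a critical point, so it lies in the Julia set. The postcritical set of $f_\infty$ is $H\cup\{0,\infty\}$. This excludes parabolic and Cremer cycles, and attracting cycles other than $0,\infty$. A rotation domain would have its boundary in $H$, and would then contain $0$ or $\infty$. Thus $f_\infty\in\mathcal X_{2,2,\theta}$, and its Julia set is the complement of the two basins. Every compact subset of these basins lies in the basins of $f_K$ for large $K$. Lemma~\ref{mainlemma} now shows that the Julia set has positive area.
\end{proof}

\subsection{Proof of Lemma \ref{mainlemma}}
From now on $N$ is fixed. Constants may depend on $N$, but not on $n$, $A$ or $K$. We always take $A$ large in terms of $N$ and $n$.

A {\it copy of level $j'$ in level $j$} is a conformal or anticonformal embedding $\lambda:\DD_5(Z')\to\C$ with $\lambda^{-1}(\cW_j)=\cW_{j'}\cap\DD_5(Z')$. Its {\it center} is $\lambda(Z')$, its {\it size} is $|\lambda'(Z')|$, and its {\it height} is $\Im Z'$.

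We need three lemmas. The first one provides the traps.

\begin{lemma}\label{traps}
There are $Y_0,q$ depending only on $N$, and $Y_1<Y_2$ depending only on $N,n$, such that the following holds for $s=kn$, $1\le k\le K$.
\begin{enumerate}
\item[(a)] Let $s-n<j\le s-q$. Then $\hat\cP_j$ has a point within $10^{-4}$ of height $1.97$. There is also a disk centered at height $1.97$, with radius between $1/C$ and $10^{-4}$, each point of which is the center of a copy of level $s$ in level $j$. These copies have height in $[Y_0,Y_1]$ and image in the doubled disk.
\item[(b)] For every $t\in[Y_0,Y_1]$ there is a disk of radius $0.04$ centered at height $t$, each point of which is the center of a copy of level $s+n$ in level $s$, with size at most $1$ and height in $[Y_0,Y_2]$.
\item[(c)] Every point with height in $[0,Y_2+1]$ is within a universal distance of $\hat\cP_s$.
\end{enumerate}
\end{lemma}

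\begin{proof}
Given $B$, let $\cK=\{\max(4R,|\Re\zeta|)\le\Im\zeta\le B\}$. As $A\to\infty$, either $y_j$ or $T_j$ tends to infinity at each level $j\geq1$, so $\zeta_*+T\ZZ$ recedes from $\cK$. Then $\Phi_-$ extends univalently along orbits to the $R/10$-neighborhood of $\cK$, and \eqref{Phi} holds near $\cK$. By \eqref{norm},
\[
\tfrac12\Im\zeta\le\Im\Phi_-(\zeta)\le CB\qquad\text{on }\cK .
\]
By Lemma~\ref{time}, near $\cK$ we have, as $A\to\infty$,
\[
-\frac1{az(\zeta)}=(\kappa_j+o(1))\int_0^\zeta e^{-2\pi iu/T}\,du,
\]
where the constant $\kappa_j$ is close to $1$ because $N$ is large. So a branch $Z(\zeta)$ of $\Exp^{-1}z(\zeta)$ satisfies
\[
1/(CB)\le|Z'(\zeta)|\le10^{-6},\qquad\Im Z(\zeta)\le\tfrac14\Im\zeta,\qquad\Im Z(4iR)<1.97 .
\]
The last inequality holds because $|va|<0.46$ and $\frac1{2\pi}\log(0.46\cdot4.1R)<1.94$.

It follows that, for each $\zeta\in\cK$, the map $Z\circ\Phi_-^{-1}$ is a copy of level $j+1$ in level $j$ centered at $Z(\zeta)$. Its size is at least $1/(CB)$, its image lies within $10^{-5}$ of its center, and its height is between $2\Im Z(\zeta)$ and $CB$. If $\Re\zeta=0$, it sends $\hat\cP_{j+1}$ into $\hat\cP_j$, since $\zeta$ is then a forward iterate of a point of $\Sigma_0$.

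The following points of height $t$ are such centers, once $B$ is large in terms of $t$ and $N$:
\begin{enumerate}
\item for each $t\ge1.97$, a point with $\Re\zeta=0$, and its integer translates;
\item at ordinary levels, all points with $t\ge Y_0$, because for large $Y_0$ they have a coordinate with $|\Re\zeta|\le T/2$ and $\Im\zeta\ge T$;
\item at special levels, for $t\geq Y_0$, all points within $0.04$ of the point $Z(i\eta)$ in (1), because $z(\zeta)\sim-1/(a\zeta)$ on $\DD_{\eta/3}(i\eta)\subset\cK$.
\end{enumerate}
Below we compose at most $2n$ such copies in a row, starting from height $1.97$. So one value $B=B(N,n)$ suffices.

At a special level the critical passage contains the points $z(\Phi_+^{-1}(i))$, for integers $i$ from a universal constant up to $A/10$. Their heights are $\frac1{2\pi}\log i+O(1)$, and consecutive heights differ by $O(1/i)$. This proves (c). Enlarging $Y_0$, we also get a point of $\hat\cP_s$ in every disk of radius $5$ centered at a height in $[Y_0,Y_2]$.

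For (a), apply (1) repeatedly, starting with $t=1.97$. The height at least doubles at each step. After $q-1$ steps, with $q=q(N)$, it exceeds $Y_0+5$, and the composed copy has size at least $1/C$. Apply (2) repeatedly, down to level $s$, to every point of the central unit disk of its domain. This gives the required disk. If instead we continue with (1) down to level $s$, we get a copy which sends a point of $\hat\cP_s$ into $\hat\cP_j$.

For (b), apply (3) once, and then (2) $n-1$ times.
\end{proof}

Choose a universal $C_1$ such that, for $j\ge1$, points of $U_j^1$ have height at least $-C_1$, points outside $U_j^1$ have height at most $C_1$, and $|\hat G_j-\mathrm{id}|\le C_1$ over $U_j^1\cap\sigma_j^{-1}(U_j^1)$. For $1\le k\le K$ put
\[
\beta_k=\sup\{\area(\cW_{kn}\cap\DD_1(Z)):-2C_1\le\Im Z\le Y_2\}.
\]
We take $Y_0$ so large that, at level $(K+1)n$, unit disks centered at heights in $[Y_0,Y_2]$ lie in $\hat\cN_{(K+1)n}$. By Lemma~\ref{ring} they contain no escaping points, and we put $\beta_{K+1}=0$.

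Fix $s=kn$ with $2\le k\le K$. By a {\it trap} we mean a copy of level $s$ in level $s$ with height in $[Y_0,Y_1]$. The second lemma says that an escaping point sees traps at many scales.

\begin{lemma}\label{exits}
Let $n$ be large and let $Z\in\cW_s$, $-2C_1-1\le\Im Z\le Y_2+1$. There are $M\ge n/C$ radii $r_1,\dots,r_M$, with $r_1\le1/100$ and $r_{i+1}\le r_i/2$, and a radius $r\le r_M$, such that:
\begin{enumerate}
\item[(a)] $\DD_{r_i}(Z)$ contains a disk of radius $r_i/C$, each point of which is the center of a trap with size at most $r_i$ and image in $\DD_{r_i}(Z)$;
\item[(b)] $\area(\cW_s\cap\DD_r(Z))\le C\beta_{k-1}r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the hyperbolic metric of the complement of $X=\overline{\cP_0}\cup\{0,\infty\}$. The map $\sigma_0$ is an isometry.

{\it Jumps.} Put $x_s=\Exp Z$. Given $x_{j+1}$, with $s-n\le j<s$, the $\sigma_j$-orbit of $\iota_j(x_{j+1})$ must leave $U_j^1$, because $Z$ escapes. Let $x_j$ be its first point outside $U^1_j$, and $x_j^-$ the point two steps earlier. Take lifts with $Z_j=\hat G_j(Z_j^-)$. Their heights lie in $[-2C_1,2C_1]$. Let $\psi,\psi_j^-,\psi_j$ be the charts at $Z,Z_j^-,Z_j$. By Lemma~\ref{charts}(a), each of the points
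\[
\psi(Z),\ \psi_{s-1}^-(Z_{s-1}^-),\ \psi_{s-1}(Z_{s-1}),\ \psi_{s-2}^-(Z_{s-2}^-),\ \dots
\]
is sent to the next by an iterate of $f$, possibly composed with $\sigma_0$.

Call a path {\it free} if its length is universally bounded and it stays at a definite universal distance from $\hat U_j\supset\hat\cP_j$. By compactness of $\cF$, free paths join $Z_j$ to height $-3C_1$ and to a lift of any point of $\varphi_j(\cS)$. We choose $L$ large enough for all the paths below to lie well inside the charts. By Lemma~\ref{charts}(c), the image of a free path has bounded hyperbolic length.

The lifts of $G_j(c_j)$ are $1$-periodic and have height near $0$. So in the chart $\psi_j$ the hyperbolic density at $Z_j$ is $\asymp1$. In the same way, by Lemma~\ref{traps}(c), the density at $Z$ in the chart $\psi$ is at least $1/C$.

{\it Expansion.} Let $s-n<j\le s-q$. Near $Z_j^-$ we have
\begin{equation}\label{step}
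\psi_j\circ\hat G_j=F\circ\psi_j^-,
\end{equation}
where $F$ is an iterate of $f$. Take a free path from $Z_j$ to height $-3C_1$, and lift its $\psi_j$-image by $F$, starting at $\psi_j^-(Z_j^-)$. The lift has bounded hyperbolic length. Read in the chart $\psi_j^-$, it is a $\hat G_j$-lift of the free path as long as it stays in $\hat U_j^1$, and so it remains within $C_1$ of that path. It must therefore reach $\partial\hat U_j^1$.

By Lemma~\ref{traps}(a) and \eqref{sector}, and since $G_j$ is close to $g_j$, some point of $\varphi_j(\cS)$ is mapped by $G_j$ into $\cP_j$. Continue from $\partial\hat U_j^1$ to a lift of this point by a free path in the closure of $\hat U_j^1$. Identity \eqref{step} persists by analytic continuation. Thus a path of bounded hyperbolic length joins $\psi_j^-(Z_j^-)$ to $F^{-1}(X)$. By Lemma~\ref{schwarz}, $F$ expands at that point by a definite factor $\Lambda>1$.

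{\it Pulling back.} Let $\lambda_j$ be the inverse branch along the orbit, read in the charts, so that $\lambda_j(Z_j)=Z$. Put $d_j=|\lambda_j'(Z_j)|$. We have shown that
\[
d_j\le C\Lambda^{j-s},\qquad d_{j'}\le C\Lambda^{j'-j}d_j\qquad(s-n\le j'\le j\le s-q).
\]
Inverse branches are univalent on simply connected sets disjoint from $X$. Suppose that $s-j$ exceeds a constant, so that $d_j$ is small. By Koebe's theorem, $\lambda_j$ continues along a free path and then over a lift of $\varphi_j(\cS)$, with derivative $\asymp d_j$ and values in $\DD_{Cd_j}(Z)$. It pulls $\cW_s$ back to $\cW_j$.

For $j>s-n$, transport the disk of Lemma~\ref{traps}(a), together with its copies, by the branch of $\hat G_j^{-1}$ provided by \eqref{sector}, and then by $\lambda_j$. This gives property (a) at the radius $Cd_j$. To obtain $r_1,\dots,r_M$, discard boundedly many values of $j$ at both ends and keep an arithmetic progression of bounded step. Finally, $\lambda_{s-n}$ has bounded distortion on a disk of definite radius about $Z_{s-n}$. This gives (b) with $r\asymp d_{s-n}$.
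\end{proof}

The third lemma plays the role of the recursive estimates for landing and escaping probabilities used in \cite{AL}.

\begin{lemma}\label{recursion}
For $2\le k\le K$ we have $\beta_k\le C\beta_{k+1}+(C/n)\beta_{k-1}$.
\end{lemma}

\begin{proof}
Fix a unit disk $D$ as in the definition of $\beta_k$. We use outer measure throughout.

By Koebe's theorem and Vitali's covering lemma, each disk in Lemma~\ref{traps}(b) meets $\cW_s$ in a set of area at most $C\beta_{k+1}$. Call a disk $\DD_r(Z)$, $r\le1$, {\it safe} if
\[
\area(\cW_s\cap\DD_{5r}(Z))\le C_2\beta_{k+1}r^2 .
\]
For a suitable $C_2$, every trap of size $r\le1$ has a safe disk of radius $\asymp r$ within distance $Cr$ of its center. By Vitali's lemma, the part of $\cW_s\cap D$ covered by safe disks has area at most $C\beta_{k+1}$. Let $X$ be the rest of $\cW_s\cap D$.

For $Z\in\C$, let $r(Z)$ be the infimum of $1$ and the sizes of all traps centered at $Z$. Put
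\[
X_i=\{Z\in X:2^{-i-1}<r(Z)\le2^{-i}\},\qquad i\geq0,
\]
and let $O_i$ be the $2^{-i}$-neighborhood of $X_i$. Safe disks miss $X$. Hence, for $i\ge1$, every dyadic square of side $2^{-i}$ which meets $X_i$ is porous for $X$. By Lemma~\ref{packing},
\begin{equation}\label{sum}
\sum_i\area(O_i)\le C .
\end{equation}
A point of $X$ with $r(Z)=0$ lies in infinitely many porous squares, so these points form a null set.

Let $Z\in X_i$. Choose a trap $\lambda$ centered at $Z$ of size at most $2^{1-i}$, or let $\lambda$ be the identity if $i=0$. Apply Lemma~\ref{exits} at $\lambda^{-1}(Z)$, and transport its conclusions by $\lambda$. On the disks given by (a) we have $r(\cdot)<2^{-i-1}$, so they miss $X_i$. Thus $Z$ lies in $M$ dyadic squares which are porous for $X_i$, with distinct sides not exceeding $2^{-i}$. From (b) we get a radius $t_Z$, smaller than all these sides, with
\[
\area(\cW_s\cap\DD_{5t_Z}(Z))\le C\beta_{k-1}t_Z^2 .
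\]

Let $E_i$ be the union of the disks $\DD_{t_Z}(Z)$, $Z\in X_i$. Each point of $E_i$ lies in the triples of $M$ porous squares. By Lemma~\ref{packing}, $M\area(E_i)\le C\area(O_i)$. Vitali's lemma then gives
\[
\area(X_i)\le C\beta_{k-1}\area(E_i)\le(C/n)\,\beta_{k-1}\area(O_i).
\]
It remains to sum over $i$ and use \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mainlemma}]
Let $C\ge2$ be the constant of Lemma~\ref{recursion}. Choose $n$ so large that $\varepsilon=C/n\le1/(4C)$, and then fix $A$. If $\beta_{k+1}\le2\varepsilon\beta_k$, then $\beta_k\le\beta_k/2+\varepsilon\beta_{k-1}$, so $\beta_k\le2\varepsilon\beta_{k-1}$. Starting from $\beta_{K+1}=0$, we obtain
\[
\beta_2\le2\varepsilon\beta_1\le\pi/4 .
\]
So at least three quarters of $\DD_1(0)$ lies outside $\cW_{2n}$. The data of the first $2n$ levels vary in a compact set which does not depend on $K$. Hence the chart $\psi_{2n,0}$ is bounded on $\DD_1(0)$, with derivative bounded below, uniformly in $K$. It sends the complement of $\cW_{2n}$ outside the two basins, and the lemma follows.
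\end{proof}

\end{document}
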